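\documentclass[letterpaper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\codim}{\operatorname{codim}}
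\renewcommand{\phi}{\varphi}

\begin{document}

\title[Globally generated vector bundles]{Globally generated vector bundles with low first Chern classes on Segre varieties, complete intersections and varieties of low codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the globally generated vector bundles of arbitrary rank on every smooth complete intersection, of any multidegree, whose dimension exceeds an absolute constant times $c_1$. We do the same on Segre varieties whose factors have large dimension. Both results come from a structure theorem whose only hypothesis on the variety is topological, and which also applies to smooth subvarieties of low codimension in projective space. The proof compares Segre classes with Harder--Narasimhan slopes and uses their integrality.
\end{abstract}

\maketitle

\section{Introduction}
A globally generated vector bundle is the pull-back of the universal quotient by a morphism to a Grassmannian, and its first Chern class measures the degree of that morphism. Such bundles have been classified one variety and one value of $c_1$ at a time. On $\PP^n$ the cases $c_1\le 3$ are due to Sierra and Ugaglia \cite{SU1,SU2} and to Anghel and Manolache \cite{AM}; for $c_1=4,5$ see the work of Anghel, Coand\u{a} and Manolache \cite{ACM1,ACM2}. Ballico, Huh and Malaspina treated the first values of $c_1$ on the quadric threefold \cite{BHMq}, on complete intersection Calabi--Yau threefolds \cite{BHMcy}, on $\PP^1\times\PP^2$ \cite{BHM12} and on $\PP^1\times\PP^1\times\PP^1$ \cite{BHM}. The last paper is our starting point.

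Two kinds of bundles occur on all these varieties: the globally generated line bundles $\Ll$, and the duals $P(\Ll)$ of the kernels of their evaluation maps $H^0(\Ll)\otimes \Oo_X\to \Ll$. According to \cite[Conjecture 0.3]{ACM1}, on $\PP^n$ they account for all bundles with $c_1<n$, apart from two exceptions with $c_1=n-1$. We show that, up to the constant, this is not special to $\PP^n$, nor to Fano varieties. It is a consequence of the topology of the variety.

We work over $\CC$. For $m\ge 1$, we say that a smooth projective variety $X$ with an ample line bundle $\Oo_X(1)$ satisfies $(\mathrm{B}_m)$ if
\begin{quote}
$X$ is simply connected and the map $\ZZ[t]\to H^*(X,\ZZ)$, $t\mapsto c_1(\Oo_X(1))$, is bijective in cohomological degrees at most $2m$.
\end{quote}
This holds for $\PP^m$. By the Lefschetz theorem it holds for every smooth complete intersection of dimension greater than $2m$. By the Barth--Larsen theorem \cite{Lar} it holds for every smooth subvariety of $\PP^N$ of dimension $n$ with $2n-N\ge 2m$.

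Let $X=X_1\times\cdots\times X_\rho$, where $\rho\ge 1$ and each factor satisfies $(\mathrm{B}_m)$. Its line bundles are the $\Oo_X(a)$ with $a\in\ZZ^\rho$, and we write $|a|$ for the sum of the entries of $a$. We call a vector bundle {\it quasi-split} if it has a filtration by subbundles whose successive quotients, its {\it factors}, are of the form $\Oo_X(a)$ with $a\in \ZZ_{\ge0}^\rho$. If $H^1$ vanishes for all line bundles on $X$, such a bundle is the direct sum of its factors. Our main result is the following.

\begin{theorem}\label{thm1}
Let $X=X_1\times\cdots\times X_\rho$, where each $X_i$ satisfies $(\mathrm{B}_m)$. Let $\Ee$ be a globally generated vector bundle of any rank on $X$ with $c=|c_1(\Ee)|>0$. If $m\ge 600\rho c$, then there is an exact sequence
\begin{equation}\label{main}
0\to \Bb^\vee\to \Aa\oplus\Oo_X^{\oplus u}\to \Ee\to 0,
\end{equation}
where $\Aa$ and $\Bb$ are quasi-split, possibly zero, and all their factors are non-trivial.
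\end{theorem}

In particular it applies to every smooth $X\subset\PP^N$ with $\dim X-\codim X\ge 1200c$, although such a variety is not known to be a complete intersection. For Segre varieties and complete intersections the answer is fully explicit.

\begin{theorem}\label{thm2}
Let $X=X_1\times\cdots\times X_\rho$, where each $X_i$ is a projective space or a smooth complete intersection of any multidegree. Let $\Ee$ be a globally generated vector bundle on $X$ with $c=|c_1(\Ee)|>0$, and assume $\dim X_i>1200\rho c$ for all $i$. Then
$$\Ee\cong \Oo_X^{\oplus h^0(\Ee^\vee)}\oplus\Big(\widetilde{\Ee}/\Oo_X^{\oplus h^1(\Ee^\vee)}\Big),\qquad
\widetilde{\Ee}=\bigoplus_{i=1}^p\Oo_X(a_i)\oplus\bigoplus_{j=1}^qP(\Oo_X(b_j)),$$
for non-zero vectors $a_i,b_j\in\ZZ^\rho_{\ge0}$, unique up to order, with $\sum a_i+\sum b_j=c_1(\Ee)$. Given such vectors, a corresponding bundle of rank $r$ exists if and only if $c_{r+1}(\widetilde{\Ee})=0$.
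\end{theorem}

Thus for $\rho=1$ the bundles with $h^0(\Ee^\vee)=h^1(\Ee^\vee)=0$ correspond to the pairs of partitions of total size $c$, and the list does not depend on $X$. For $\rho=1$ both bounds are optimal up to the constant. Indeed $\Omega_{\PP^n}(2)$ is globally generated with $c_1=n-1$, and for $n\ge3$ it has no resolution (\ref{main}) because $H^1(\Omega_{\PP^n})\neq0$. We have not tried to optimize the constants. In particular we do not reach the exact range predicted in \cite{ACM1} for $\PP^n$, and we say nothing about threefolds.

On the way we prove a splitting theorem which needs no sections.

\begin{theorem}\label{thm3}
Let $X$ be as in Theorem \ref{thm1} and let $\Ee$ be a vector bundle of rank $r$ on $X$ with $c=|c_1(\Ee)|$. Then $\Ee$ is quasi-split in each of the following cases:
\begin{itemize}
\item[(i)] $\Ee$ is nef and $m\ge 50(c+r)$;
\item[(ii)] $\Ee$ is ample and $m\ge 250c$.
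\end{itemize}
\end{theorem}

Apart from the classifications quoted above, the closest earlier results are the Babylonian tower theorems of Barth--Van de Ven, Tyurin and Sato \cite{BV,Ty,Sa}, their extension by Penkov and Tikhomirov \cite{PT}, and Ran's theorem in codimension two \cite{Ran}. They concern bundles of fixed rank and rely on the lines of the variety. Here the rank is arbitrary, and $X$ may be of general type and contain no rational curve. Bryant \cite{Br} described the globally generated bundles for which a Schur class of degree $2$ or $3$ vanishes. Section $4$ is in the same spirit, with a different method.

The paper is organized as follows. In Section $2$ we bound Segre classes in terms of Harder--Narasimhan slopes. In Section $3$ we combine this bound with a lemma on rational functions with integer coefficients and prove Theorem \ref{thm3}. In Section $4$ we prove Theorem \ref{thm1}. We show that the total Segre class of $\Ee$ is a rational function of low degree and that this forces $\Ee$ to have many sections with large zero loci. These sections form a linear space, which generates $\Aa$ outside a set of large codimension. In Section $5$ we deduce Theorem \ref{thm2} and two consequences.


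\section{Preliminaries}

Throughout, $X=X_1\times\cdots\times X_\rho$ and each $X_i$ satisfies $(\mathrm{B}_m)$. Set $n_i=\dim X_i\ge m$ and $n=\dim X$, and let $t_i$ be the pull-back of $c_1(\Oo_{X_i}(1))$. By the K\"unneth formula, for $k\le m$ the group $H^{2k}(X,\ZZ)$ is the group of forms of degree $k$ in $\ZZ[t_1,\dots,t_\rho]$. So an identity in cohomology between polynomials of degree at most $m$ is an identity of polynomials. We also have $H^1(\Oo_X)=0$ and $\mathrm{Pic}(X)=\ZZ^\rho$.

We use the polarization $\Theta=\sum (n_i/n)t_i$ and set
$$\langle\gamma\rangle=\gamma\cdot\Theta^{n-k}/\Theta^n\qquad\text{for }\gamma\in H^{2k}(X,\QQ).$$
For a monomial $t^\alpha$ of degree $k\le m$ we have
\begin{equation}\label{mono}
\langle t^\alpha\rangle=\frac{n^k(n-k)!}{n!}\prod_i\frac{n_i!}{n_i^{\alpha_i}(n_i-\alpha_i)!},
\end{equation}
and in particular $\langle t_i\rangle=1$. The slope of a torsion-free sheaf $\Ff$ is $|c_1(\Ff)|/\rk\Ff$. By the {\it slopes} of $\Ff$ we mean the slopes $\mu_1\ge\dots\ge\mu_{\rk \Ff}$ of its Harder--Narasimhan quotients, each repeated according to the rank.

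\begin{lemma}\label{classes}
\begin{enumerate}
\item Assume that $\gamma\in H^{2k}(X,\ZZ)$, $k\le m$, has non-negative intersection with all monomials of degree $n-k$. Then its coefficients are non-negative. If moreover $\gamma\ne0$ and $k\le m/2$, then $\langle\gamma\rangle\ge2^{-k}$.
\item Two subvarieties of $X$ whose codimensions add up to at most $m$ meet.
\end{enumerate}
\end{lemma}
\begin{proof}
The coefficient of $t^\alpha$ in $\gamma$ is a positive multiple of $\gamma\cdot\prod t_i^{n_i-\alpha_i}$, and (\ref{mono}) gives $\langle t^\alpha\rangle\ge 2^{-k}$ for $k\le m/2$. In (2) the two classes are non-zero polynomials, so their product is non-zero.
\end{proof}

For a vector bundle $\Ee$ of rank $r$, let $\pi:\PP(\Ee)\to X$ be the bundle of one-dimensional quotients and $\xi=c_1(\Oo_{\PP(\Ee)}(1))$. The total Segre class is
$$s(\Ee)=c(\Ee^\vee)^{-1}=\sum_k\pi_*\xi^{r-1+k}.$$
Let $\Sigma\subseteq\PP(\Ee)$ be an irreducible subvariety of codimension $e\le\min\{m,r-1\}$. Write $[\Sigma]=\sum_{i=0}^e\nu_i\xi^{e-i}$ with $\nu_i\in H^{2i}(X,\ZZ)$, and set
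$$F_\Sigma=\nu_0+\dots+\nu_e,\qquad \sigma_k(\Sigma)=\pi_*\big(\xi^{r-1-e+k}\,[\Sigma]\big)\in H^{2k}(X,\ZZ).$$
Then $F_\Sigma$ is a non-zero polynomial of degree at most $e$ with integer coefficients. Its constant term is the degree of the general fibre of $\Sigma\to X$. The projection formula gives
\begin{equation}\label{push}
F_\Sigma\cdot s(\Ee)=\sum_{k\ge0}\sigma_k(\Sigma).
\end{equation}

If $\Qq\neq0$ is a torsion-free quotient of $\Ee$, let $\Sigma_\Qq\subseteq \PP(\Ee)$ be the closure of the part of $\PP(\Qq)$ lying over the open set where $\Qq$ is locally free. It has codimension $r-\rk\Qq$, and $\sigma_0(\Sigma_\Qq)=1$, $\sigma_1(\Sigma_\Qq)=c_1(\Qq)$.

Let $h_k$ be the complete symmetric polynomial of degree $k$. The next statement is an asymptotic form of the Le Potier--Simpson estimate \cite[Section 3.3]{HL}. Over a curve, volumes on $\PP(\Ee)$ were expressed through the slopes by Wolfe \cite{Wo} and by H. Chen.

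\begin{proposition}\label{volume}
Let $\Ee$ be nef and let $\Qq\neq 0$ be a torsion-free quotient of $\Ee$ with slopes $\mu_1,\dots,\mu_d$. Then $\mu_d\ge0$ and
$$0\le\langle\sigma_k(\Sigma_\Qq)\rangle\le h_k(\mu_1,\dots,\mu_d)\qquad\text{for }0\le k\le n.$$
\end{proposition}
\begin{proof}
Only the upper bound for $k\ge1$ needs a proof. Take $\ell$ large and divisible and general divisors $D_1,\dots,D_{n-1}\in|\ell\Theta|$. Let $C$ be their intersection and $\delta=\Theta\cdot C=\ell^{n-1}\Theta^n$. By Flenner's restriction theorem \cite[Theorem 7.1.1]{HL}, $\Qq_{|C}$ is a vector bundle whose slopes, in the usual sense, are the $\delta\mu_i$. Since the characteristic is zero, the slopes of $S^j\Qq_{|C}$ are the numbers $\delta\,\beta\cdot\mu$ with $\beta\in\ZZ_{\ge0}^d$ and $|\beta|=j$.

By the Bertini theorem $\Sigma'=\Sigma_\Qq\cap\pi^{-1}(D_1\cap\dots\cap D_{n-k})$ is integral, of dimension $d-1+k$. Its smooth locus contains $\PP(\Qq_{|C})$, with conormal bundle $\pi^*\Oo_C(-\ell\Theta)^{\oplus(k-1)}$. We filter the sections of $\Oo_{\Sigma'}(j)$ by their order of vanishing along $\PP(\Qq_{|C})$. A bundle on $C$ with slopes $\lambda_i$ has at most $\sum_{\lambda_i\ge0}(\lambda_i+1)$ independent sections. Hence, with $\alpha$ running over $\ZZ_{\ge0}^{k-1}$,
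\begin{align*}
h^0(\Oo_{\Sigma'}(j))&\le\sum_\alpha h^0\big(C,S^j\Qq_{|C}(-|\alpha|\ell\Theta)\big)
\le\sum_{|\beta|=j}\ \sum_{\ell|\alpha|\le\beta\cdot\mu}\big(\delta(\beta\cdot\mu-\ell|\alpha|)+1\big)\\
&=\frac{\delta}{\ell^{k-1}}\sum_{|\beta|=j}\frac{(\beta\cdot\mu)^k}{k!}+O(j^{d+k-2})\\
&=\ell^{n-k}\Theta^n\,h_k(\mu)\frac{j^{d-1+k}}{(d-1+k)!}+O(j^{d+k-2}).
\end{align*}
The last equality follows from $\sum_{|\beta|=j}\prod_i\binom{\beta_i}{\gamma_i}=\binom{j+d-1}{k+d-1}$ for $|\gamma|=k$. Since $\xi$ is nef, the asymptotic Riemann--Roch theorem \cite[Corollary 1.4.41]{Laz} gives the same expression for $h^0(\Oo_{\Sigma'}(j))$, with $\langle\sigma_k(\Sigma_\Qq)\rangle$ in place of $h_k(\mu)$.
\end{proof}

The next lemma is what allows us to ignore the rank.

\begin{lemma}\label{vanish}
Let $\Ee$ be nef of rank $r$ with $c=|c_1(\Ee)|>0$. If $r\ge4c$ and $m\ge28c$, then $\Ee$ has a torsion-free quotient $\Qq$ with $\rk\Qq>r-4c$ and $\sigma_{14c}(\Sigma_\Qq)=0$.
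\end{lemma}
\begin{proof}
The slopes of $\Ee$ are non-negative with sum $c$, so fewer than $4c$ of them exceed $1/4$. Let $\Qq$ be the quotient of $\Ee$ by the corresponding term of the Harder--Narasimhan filtration, and let $\mu_i\le1/4$ be its slopes. By convexity $(1-3\mu_i)^{-1}\le256^{\mu_i}$. Since $(3/2)^{14}>256$, for $k=14c$ we get
$$h_k(\mu)\le3^{-k}\prod_i(1-3\mu_i)^{-1}\le3^{-k}256^c<2^{-k}.$$
As $\xi$ and the $t_i$ are nef, Lemma \ref{classes} (1) applies to $\sigma_k(\Sigma_\Qq)$. By Proposition \ref{volume} this class is zero.
\end{proof}

We shall use the following two theorems. In the first one, the inequality is Bogomolov's. In the case of equality $\Gg$ is an iterated extension of unitary flat bundles by \cite[Theorems 1 and 2]{Si}, and so it is trivial because $X$ is simply connected.

\begin{theorem}[{\cite[Theorem 7.3.1]{HL}, \cite{Si}}]\label{bog}
Assume $\rho=1$ and $m\ge2$. Let $\Gg$ be a semistable reflexive sheaf of slope $\mu$. Then $2\langle\ch_2(\Gg)\rangle\le\mu^2\rk\Gg$. If $\mu=0$ and equality holds, then $\Gg$ is a trivial vector bundle.
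\end{theorem}

\begin{theorem}[{\cite[Theorem 2.3.1]{dCM}}]\label{lef}
Let $Z$ be a smooth projective variety of dimension $d$ and $\phi:Z\to\PP^N$ a morphism. Assume that $2\dim T-\dim\phi(T)\le d$ for every irreducible subvariety $T\subseteq Z$. Then the product with $c_1(\phi^*\Oo(1))^j$ is an isomorphism $H^{d-j}(Z,\QQ)\to H^{d+j}(Z,\QQ)$ for all $j\ge0$.
\end{theorem}

\begin{remark}\label{ext}
Let $Z\subset X$ be closed of codimension at least $3$. For every vector bundle $\Gg$ on $X$ we have $H^1(X,\Gg)=H^1(X\setminus Z,\Gg)$. So an iterated extension of line bundles on $X\setminus Z$ extends to one on $X$. Hence a reflexive sheaf on $X$ which is quasi-split on $X\setminus Z$ is a quasi-split vector bundle, with the same factors in the same order.
\end{remark}


\section{Warm-up and Case of low rank}

We start with the Chern roots. The use of Schwarzenberger's conditions to force them to be integers in high dimension goes back to \cite{BV}. We need a version with a linear bound.

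\begin{lemma}\label{roots}
Assume $\rho=1$. Let $\Ee$ be nef of rank $r$ with $c_1(\Ee)=c\ge r$. If $m\ge25c$, then $c(\Ee)=\prod_{i=1}^r(1+a_it)$ with $a_i\in\ZZ$.
\end{lemma}
\begin{proof}
Write $c(\Ee)=\sum\gamma_kt^k=\prod_{i=1}^r(1+a_it)$ with $a_i\in\CC$. We have $0\le\gamma_k\le c^k$ by \cite[Corollary 2.6]{DPS}, and so $|a_i|\le2c$.

By $(\mathrm{B}_m)$ and the Hurewicz theorem, the map $X\to\PP^\infty$ classifying $\Oo_X(1)$ is $2m$-connected. Thus there is a continuous map $\PP^m\to X$ which pulls $t$ back to the hyperplane class $h$. The Chern character of any topological vector bundle on $\PP^m$ is a polynomial in $\ee^h-1$ with integer coefficients. Applying this to the pull-back of $\Ee(j)$, we get $\sum_i\binom{a_i+j}{k}\in\ZZ$ for all $j\in\ZZ$ and $k\le m$.

Set $\beta_k(x)=\binom{x+\lfloor k/2\rfloor}{k}$. The zeros of $\beta_k$ are integers, the mean of their absolute values is at most $k/4$, and $\beta_k$ divides $\beta_{k+1}$. For $24c\le k\le25c$ the inequality between the arithmetic and geometric means gives
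$$\Big|\sum_i\beta_k(a_i)\Big|\le r\,\frac{(2c+k/4)^k}{k!}\le c\,(\ee/3)^{24c}<1.$$
So these sums vanish. Hence $\sum_i\psi(a_i)=0$ for every multiple $\psi$ of $\beta_{24c}$ of degree at most $25c$. Taking $\psi=\beta_{24c}\cdot\prod_{a_j\ne a_i}(x-a_j)$, we get $\beta_{24c}(a_i)=0$.
\end{proof}

The next lemma is the main point of this section. It rests on the classical fact, exploited by Fekete and P\'olya, that a non-constant polynomial with integer coefficients cannot be small on an interval of length $4$.

\begin{lemma}\label{arith}
Let $a_1\ge\dots\ge a_r\ge1$ be integers with sum $c$, and let $0\le f<r$. Let $F\in\ZZ[t]$ have constant term $1$ and degree at most $f$, and write
$$\frac{F(t)}{\prod_{i=1}^r(1-a_it)}=\sum_{k\ge0}u_kt^k.$$
If $|u_k|\le h_k(a_{f+1},\dots,a_r)$ for all $k\le50c$, then $F=\prod_{i\le f}(1-a_it)$.
\end{lemma}
\begin{proof}
Set $a=a_{f+1}$, $J=\{f+1,\dots,r\}$, $d=r-f$ and $v_k=h_k(a_{f+1},\dots,a_r)$. Write in lowest terms
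$$R(x):=\frac{x^fF(1/x)}{\prod_{i\le f}(x-a_i)}=\frac{R_1(x)}{\prod_{i\in I}(x-a_i)},$$
where $I\subseteq\{1,\dots,f\}$ and $R_1\in\ZZ[x]$ is monic of degree $|I|$. We assume $I\ne\emptyset$ and look for a contradiction.

\quad (a) We first bound $R$ on the real axis. Set
$$\Phi(z)=\frac{R(z)}{\prod_{i\in J}(z-a_i)}=\sum_{k\ge0}u_kz^{-k-d},\qquad T^\pm(z)=\prod_{i\in I\cup J}(z^{a_i}\pm a_i^{a_i}).$$
For a rational function $\psi(z)$ regular at the points $a_i$, $i\in I\cup J$, let $\lambda(\psi)$ be the sum of the residues of $\psi\Phi$ at these points. Then $\lambda(\psi T^-)=0$ and $\lambda(1/(x-z))=\Phi(x)$. Moreover $\lambda(z^j)=u_{j-d+1}$ for $j\ge0$, where $u_k=0$ for $k<0$.

Take a real number $x\ge a+1/4$ different from the $a_i$, $i\in I$, and set $y=\sqrt{ax}$. From $v_{k+j}\ge a^jv_k$ we get
$$v_ky^{-k}\le(1-a/y)\sum_jv_jy^{-j}=\prod_{i>f+1}(1-a_i/y)^{-1},$$
and so
\begin{equation}\label{lam}
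|\lambda(z^j)|\le y^j\prod_{i>f+1}(y-a_i)^{-1}\qquad\text{for }0\le j\le50c.
\end{equation}
With $K=49c$, apply $\lambda$ to the identity
$$\frac1{x-z}=\sum_{j<K}\frac{z^j}{x^{j+1}}+\frac{z^K}{x^KT^-(x)}\cdot\frac{T^-(x)-T^-(z)}{x-z}+\frac{z^KT^-(z)}{x^KT^-(x)(x-z)}.$$
The first term contributes at most $\sum_kv_kx^{-k-d}=\prod_{i\in J}(x-a_i)^{-1}$ in absolute value, and the third one contributes $0$. The second one is a polynomial in $z$ of degree less than $50c$. By (\ref{lam}) it contributes at most
$$\frac{y^K}{x^K|T^-(x)|}\cdot\frac{T^+(x)-T^+(y)}{x-y}\prod_{i>f+1}(y-a_i)^{-1}.$$
Since $x-y\ge y-a$, we obtain
\begin{equation}\label{eta}
|R(x)|\le1+\eta(x),\qquad \eta(x)=\Big(\frac yx\Big)^K\prod_{i\in I\cup J}\frac{x^{a_i}+a_i^{a_i}}{|x^{a_i}-a_i^{a_i}|}\ \prod_{i\in J}\frac{x-a_i}{y-a_i}.
\end{equation}

\quad (b) Set $\tau=\log(x/y)=\frac12\log(x/a)$, so that $a\tau\ge\frac12\log(5/4)>1/9$. We claim that
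\begin{equation}\label{factors}
\frac{x^{a_i}+a_i^{a_i}}{x^{a_i}-a_i^{a_i}}\le\ee^{27\tau a_i}\ \text{ if }a_i\le x-\tfrac14,\qquad
\frac{x-a_i}{y-a_i}\le\ee^{14\tau a_i}\ \text{ if }i\in J.
\end{equation}
For the first inequality, $\theta=(a_i/x)^{a_i}$ satisfies $\theta\le4/5$ and $\theta\le a_i/a\le9\tau a_i$, and we have $(1+\theta)/(1-\theta)\le\ee^{3\theta}$ on $[0,4/5]$. For the second one, assume first $a_i\ge a/2$. The ratio is then at most $(x-a)/(y-a)=1+\ee^\tau\le2\ee^\tau$, and $\log2\le18\tau a_i\log2\le13\tau a_i$. If $a_i<a/2$, the ratio is at most $1+2(x-y)/y\le\ee^{2\tau}$.

\quad (c) Let $b=\max_{i\in I}a_i$ and assume $b>a$. Multiply (\ref{eta}) by $\prod_{i\in I}|x-a_i|$ and let $x$ tend to $b$. In the limit, an index $i\in I$ with $a_i=b$ contributes the factor $2$, and one with $a_i<b$ contributes at most $(b-a_i)\ee^{27\tau a_i}$. For $i\in I$, both $2$ and $b-a_i$ are at most
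$$1+b-a\le(b/a)^a=\ee^{2\tau a}\le\ee^{2\tau a_i}.$$
An index $i\in J$ contributes at most $\ee^{41\tau a_i}$. Thus $|R_1(b)|\le\ee^{\tau(41c-K)}<1$. This is absurd, because $R_1(b)$ is a non-zero integer.

\quad (d) Now assume $a_i=a$ for all $i\in I$. By (\ref{factors}) we have $\eta(x)\le\ee^{\tau(41c-K)}<1$ for all $x\ge a+1/4$. So $R(a+1/w)$ is a polynomial in $w$ of degree $|I|\ge1$, with integer coefficients, whose absolute value is less than $2$ on $[0,4]$. By Chebyshev's theorem the maximum of its absolute value on $[0,4]$ is at least twice the absolute value of its leading coefficient, a contradiction.
\end{proof}

\begin{proposition}\label{one}
Assume $\rho=1$. Let $\Ee$ be nef of rank $r$, with $m\ge50(c_1(\Ee)+r)$. Then there are subbundles $0=\Ee_0\subset\dots\subset\Ee_r=\Ee$ with $\Ee_i/\Ee_{i-1}\cong\Oo_X(a_i)$ and $a_1\ge\dots\ge a_r\ge0$.
\end{proposition}
\begin{proof}
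By Lemma \ref{roots} applied to $\Ee(1)$, the Chern roots of $\Ee$ are integers. They are non-negative, because the Chern classes of $\Ee$ are. Replacing $\Ee$ by $\Ee(1)$, we may assume that the roots are $a_1\ge\dots\ge a_r\ge1$ and that $m\ge50\sum a_i$.

Let $\mu_1\ge\dots\ge\mu_r$ be the slopes of $\Ee$ and set $\Delta(j)=\sum_{i\le j}(\mu_i-a_i)$. We have $\Delta(0)=\Delta(r)=0$, and $\Delta$ is convex between the ranks of two consecutive terms of the Harder--Narasimhan filtration. So $\Delta$ attains its maximum at the rank $f<r$ of one of these terms, possibly the zero term. Let $\Qq$ be the quotient of $\Ee$ by this term. By the choice of $f$,
$$\mu_{f+1}+\dots+\mu_j\le a_{f+1}+\dots+a_j\qquad\text{for all }j>f.$$
On the positive orthant $h_k$ is symmetric, non-decreasing and convex, being a constant multiple of the mean of $(\beta\cdot\mu)^k$ over the points $\beta$ of the standard simplex. Thus $h_k(\mu_{f+1},\dots,\mu_r)\le h_k(a_{f+1},\dots,a_r)$ by weak majorization \cite[Chapter 3]{MO}.

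By (\ref{push}) and Proposition \ref{volume}, the polynomial $F_{\Sigma_\Qq}$ satisfies the assumptions of Lemma \ref{arith}. Hence it equals $\prod_{i\le f}(1-a_it)$. The part of degree $1$ of (\ref{push}) gives $c_1(\Qq)=\sum_{i>f}a_i$, i.e. $\Delta(f)=0$. Therefore $\Delta\le0$, and so $\sum\mu_i^2\le\sum a_i^2$, with equality only if $\mu_i=a_i$ for all $i$.

On the other hand, if the $\Gg_j$ are the Harder--Narasimhan quotients of $\Ee$, Theorem \ref{bog} gives
$$\sum a_i^2=2\langle\ch_2(\Ee)\rangle=2\sum_j\langle\ch_2(\Gg_j)\rangle\le2\sum_j\langle\ch_2(\Gg_j^{\vee\vee})\rangle\le\sum\mu_i^2.$$
Hence equality holds everywhere. It follows that $\mu_i=a_i$ for all $i$ and that $\Gg_j=\Gg_j^{\vee\vee}$ outside a set of codimension at least $3$. By Theorem \ref{bog} again, each $\Gg_j^{\vee\vee}$ is a trivial bundle twisted by its slope. We conclude by Remark \ref{ext}.
\end{proof}

\begin{lemma}\label{sub}
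In the situation of Proposition \ref{one}, every subbundle $\Kk\subseteq\Ee$ is nef.
\end{lemma}
\begin{proof}
We use induction on $r$. Since $r\le m$, the equality $c(\Ee)=c(\Kk)c(\Ee/\Kk)$ holds in $\ZZ[t]$. So the non-zero Chern roots of $\Ee/\Kk$ are some of the $a_i$, and Proposition \ref{one} applies to the nef bundle $\Ee/\Kk$. Its factors have degree at most $a_1$, so the map $\Ee_1=\Oo_X(a_1)\to\Ee/\Kk$ is either zero or nowhere zero. In the first case $\Kk$ is an extension of a subbundle of $\Ee/\Ee_1$ by $\Ee_1$. In the second case $\Kk$ is itself a subbundle of $\Ee/\Ee_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Call a {\it slice} of $X$ a copy of some $X_i$ obtained by fixing the other coordinates. We prove (i) by induction on $\rho$ and on $r$, assuming only that $\Ee$ is nef on every slice. The case $\rho=1$ is Proposition \ref{one}. Write $X=X_1\times X'$, with projection $\mathrm{pr}':X\to X'$.

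The Chern roots of $\Ee_{|X_1\times\{x'\}}$ do not depend on $x'$. Let $a$ be the largest one and $d$ its multiplicity. By Proposition \ref{one} and the vanishing of $H^1(\Oo_{X_1})$, the sections of $\Ee(-a,0,\dots,0)$ on $X_1\times\{x'\}$ form a space of dimension $d$ and generate a subbundle of rank $d$. By Grauert's theorem $\Gg=\mathrm{pr}'_*\Ee(-a,0,\dots,0)$ is locally free of rank $d$, and $\Kk=\Oo_{X_1}(a)\boxtimes\Gg$ is a subbundle of $\Ee$. On every slice $\Ee/\Kk$ is nef, and so is $\Kk$ by Lemma \ref{sub}. In particular the first Chern classes of both have non-negative entries. By induction $\Gg$ and $\Ee/\Kk$ are quasi-split, and hence so is $\Ee$.

If $\Ee$ is ample, then $\langle\sigma_k(\Sigma_\Qq)\rangle>0$ for every $\Qq$ and every $k\le n$. Lemma \ref{vanish} gives $r<4c$, and so (ii) follows from (i).
\end{proof}

In the next section we need to allow singularities of large codimension.

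\begin{proposition}\label{sheaf}
Let $\Ff$ be a reflexive sheaf of rank $p\ge1$ on $X$, which is locally free and globally generated outside a closed set $Z$, and set $c=|c_1(\Ff)|$. Assume that, for some integer $m'\ge50(c+p)$, we have $m\ge2m'+1$ and $\codim Z>\rho(2m'+1)$. Then $\Ff$ is a quasi-split vector bundle.
\end{proposition}
\begin{proof}
Let $\Gg$ be a reflexive sheaf on $X$, let $\mathrm{pr}:X\to X_i$ be a projection and let $D\in|\Oo_{X_i}(\ell)|$ be general, with $\ell\gg0$. The sheaf $\mathrm{pr}_*\Gg$ is reflexive \cite[Corollary 1.7]{Ha}, so $(\mathrm{pr}_*\Gg)(-D)$ has no cohomology in degrees $0$ and $1$. Since $D$ contains no associated point of $R^1\mathrm{pr}_*\Gg$, we have $\mathrm{pr}_*(\Gg_{|\mathrm{pr}^{-1}D})=(\mathrm{pr}_*\Gg)_{|D}$. Thus $H^0(\Gg)\to H^0(\Gg_{|\mathrm{pr}^{-1}D})$ is bijective. Moreover $\Gg_{|\mathrm{pr}^{-1}D}$ is again reflexive \cite[Corollary 1.1.14]{HL}.

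Repeating this, we find smooth complete intersections $Y_i\subseteq X_i$ of dimension $2m'+1$ such that $Y=\prod Y_i$ does not meet $Z$, and such that $H^0(\Gg)\to H^0(\Gg_{|Y})$ is bijective for the finitely many sheaves
\begin{equation}\label{list}
\Gg=(\Ff^{\otimes j})^{\vee\vee}(-b),\qquad j\le2p,\quad b\in\ZZ^\rho_{\ge0},\quad|b|\le2c.
\end{equation}
By the Lefschetz theorem each $Y_i$ satisfies $(\mathrm{B}_{m'})$. So $\Ff_{|Y}$ is quasi-split by Theorem \ref{thm3}.

Its filtration is given by nowhere vanishing sections $\omega_j$ of $(\bigwedge^j\Ff)(-b_j)_{|Y}$, with $b_j\in\ZZ_{\ge0}^\rho$ and $|b_j|\le c$, which satisfy the quadratic Pl\"ucker relations of the flag variety. By (\ref{list}) the $\omega_j$ extend to $X$ and the extensions satisfy the same relations. Hence $\Ff$ is quasi-split outside a closed set $Z'$ disjoint from $Y$. The map $H^{2k}(X,\ZZ)\to H^{2k}(Y,\ZZ)$ is injective for $k\le2$, so every subvariety of codimension at most $2$ meets $Y$. Thus $\codim Z'\ge3$ and Remark \ref{ext} applies.
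\end{proof}


\section{Case of arbitrary rank}

In this section $\Ee$ is globally generated of rank $r$, with $c=|c_1(\Ee)|>0$ and $m\ge600\rho c$. Fix an exact sequence
$$0\to\Ss\to W\otimes\Oo_X\to\Ee\to0,$$
where $W$ is a finite-dimensional vector space, not necessarily contained in $H^0(\Ee)$. The bundle $\Ee'=\Ss^\vee$ is generated by $W^\vee$, it has rank $r'=\dim W-r$, and $c_1(\Ee')=c_1(\Ee)$. As in \cite{SU2,ACM1}, we use the symmetry between $\Ee$ and $\Ee'$. Until the end of the proof we assume $r,r'>m$. This can be achieved by adding a trivial summand to $\Ee$ and enlarging $W$.

A point of $\PP(\Ee)$ is a pair $(x,[y])$ with $0\ne y\in\Ee_x^\vee\subseteq W^\vee$. Let $\phi$ be the morphism $(x,[y])\mapsto[y]$, so that $\xi=c_1(\phi^*\Oo(1))$. The map $\pi$ embeds each fibre of $\phi$ in $X$. For an irreducible subvariety $\Sigma\subseteq\PP(\Ee)$, let $e(\Sigma)$ be its codimension, and let $g(\Sigma)$ be the codimension in $X$ of the general fibre of $\Sigma\to\phi(\Sigma)$. Then
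\begin{equation}\label{dim}
\dim\phi(\Sigma)=r-1-e(\Sigma)+g(\Sigma).
\end{equation}
If $e(\Sigma)\le m$, it follows that
\begin{equation}\label{top}
\sigma_k(\Sigma)=0\ \text{ for }k>g(\Sigma),\qquad\langle\sigma_{g(\Sigma)}(\Sigma)\rangle>0.
\end{equation}

\begin{lemma}\label{rational}
There are coprime polynomials $F,G\in\QQ[t_1,\dots,t_\rho]$ with constant term $1$, of degrees $p<4c$ and $q<4c$ respectively, such that
\begin{equation}\label{FG}
F(t)\,s(\Ee)=G(t),\qquad G(-t)\,s(\Ee')=F(-t)\qquad\text{in }H^*(X,\QQ).
\end{equation}
If $\Sigma\subseteq\PP(\Ee)$ is irreducible with $e(\Sigma)+q\le m$ and $g(\Sigma)+p\le m$, then there is a polynomial $R\ne0$ such that
\begin{equation}\label{div}
F_\Sigma=RF,\qquad\sum_k\sigma_k(\Sigma)=RG,\qquad\deg R\le\min\{e(\Sigma)-p,\ g(\Sigma)-q\}.
\end{equation}
\end{lemma}
\begin{proof}
Take $\Qq$ as in Lemma \ref{vanish}, so that $e(\Sigma_\Qq)<4c$. The number $\langle\sigma_k(\Sigma_\Qq)\rangle$ is positive for $k=0$ and for $k=g(\Sigma_\Qq)$. By the Khovanskii--Teissier inequalities \cite[Section 1.6]{Laz} it is positive for all $k$ in between. Hence $g(\Sigma_\Qq)<14c$. By (\ref{push}) and (\ref{top}), $F_{\Sigma_\Qq}s(\Ee)$ is a polynomial of degree less than $14c$. A common factor of this polynomial and $F_{\Sigma_\Qq}$ has non-zero constant term, so it is invertible in $H^*(X,\QQ)$. Cancelling the greatest one, we get $F$ and $G$ satisfying the first equality in (\ref{FG}), with $p<4c$ and $q<14c$. The second equality follows from $s(\Ee')=c(\Ss)^{-1}=c(\Ee)$.

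For $\Sigma$ as in the statement, (\ref{push}) gives $F_\Sigma G=F\sum_k\sigma_k(\Sigma)$. Both sides have degree at most $m$, so this is an identity of polynomials. Since $F$ and $G$ are coprime, we get (\ref{div}).

Finally, the first step applied to $\Ee'$ gives $\Sigma'\subseteq\PP(\Ee')$ with $e(\Sigma')<4c$ and $g(\Sigma')<14c$. The analogue of (\ref{div}) for $\Ee'$ gives $q\le e(\Sigma')<4c$.
\end{proof}

\begin{lemma}\label{extremal}
There is an irreducible subvariety $\Sigma\subseteq\PP(\Ee)$ with $e(\Sigma)=p$, $g(\Sigma)=q$ and $\pi(\Sigma)=X$.
\end{lemma}
\begin{proof}
It is enough to find $\Sigma$ with $e(\Sigma)+g(\Sigma)\le p+q$. Indeed (\ref{div}) then gives $e(\Sigma)=p$ and $g(\Sigma)=q$, with $R$ constant. So $F_\Sigma$ has non-zero constant term, i.e. $\pi(\Sigma)=X$.

The integers $e$ and $g$ make sense for the restriction of $\Ee$ to any smooth subvariety $X'\subseteq X$, codimensions being taken in $\PP(\Ee_{|X'})$ and in $X'$.

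\quad{\emph{Claim}}: Let $Y\subset X'$ be a general member of a sufficiently high multiple of a very ample linear system. For every irreducible $T\subseteq\PP(\Ee_{|Y})$ with $g(T)<\dim Y$ there is an irreducible $\Sigma\subseteq\PP(\Ee_{|X'})$ with $e(\Sigma)\le e(T)$ and $g(\Sigma)\le g(T)$.

\quad{\emph{Proof of Claim}}: We restrict $\phi$ to $\PP(\Ee_{|X'})$. Let $Z_j$ be the closed set of points at which the fibre of $\phi$ has dimension at least $j$. Since $Y$ is general, $\pi^{-1}(Y)$ contains no irreducible component of any $Z_j$. A curve imposes at least $\ell+1$ conditions on the $\ell$-th multiple of a very ample system, while the fibres of $\phi$ depend on fewer than $\dim W$ parameters. So $\pi^{-1}(Y)$ contains no irreducible component of positive dimension of any fibre.

The general fibre of $T\to\phi(T)$ has dimension $d=\dim Y-g(T)\ge1$, and therefore $T\subseteq Z_{d+1}$. Let $\Sigma$ be an irreducible component of $Z_{d+1}$ containing $T$. Then $\dim\Sigma\ge\dim T+1$, and the general fibre of $\Sigma\to\phi(\Sigma)$ has dimension at least $d+1$. \qed

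Cutting $X$ successively by hypersurfaces as in the \emph{Claim}, we reach a smooth variety $Y$ of dimension $p+q+1$. Then $\PP(\Ee_{|Y})$ has dimension $r+p+q$. Let $F_i$ be the part of degree $i$ of $F$ and set
$$\nu=\sum_{i=0}^pF_i\,\xi^{p-i}\in H^{2p}(\PP(\Ee_{|Y}),\QQ).$$
We have $\nu\ne0$, because $F_0=1$ and $p<r$. For $j\ge0$ the class $\pi_*(\xi^{r+q-p+j}\nu)$ is the part of degree $q+1+j$ of $Fs(\Ee)=G$, which is zero. Hence $\xi^{r+q-p}\nu=0$, and so the conclusion of Theorem \ref{lef} fails on $\PP(\Ee_{|Y})$.

Thus there is an irreducible $T\subseteq\PP(\Ee_{|Y})$ such that $\dim T-\dim\phi(T)$ exceeds the codimension of $T$, i.e. $\dim Y-g(T)>e(T)$. This means $e(T)+g(T)\le p+q$, and the \emph{Claim} takes us back to $X$.
\end{proof}

\begin{proposition}\label{linear}
There is a linear subspace $V\subseteq W$ of codimension $r-p+q$ such that the map $V\otimes\Oo_X\to\Ee$ has constant rank $p$ outside a closed set of codimension greater than $m-p-q$.
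\end{proposition}
\begin{proof}
\quad (a) Take $\Sigma$ as in Lemma \ref{extremal}. The same lemma for $\Ee'$ gives $\Sigma'\subseteq\PP(\Ee')$ with $e(\Sigma')=q$ and $g(\Sigma')=p$. Let $U\subseteq W^\vee$ and $V\subseteq W$ be the affine cones over the images of $\Sigma$ and $\Sigma'$. By (\ref{dim}),
$$\dim U=r-p+q,\qquad\dim V=r'-q+p,$$
and so $\dim U+\dim V=\dim W$.

Take non-zero vectors $y\in U$ and $w\in V$. The set of $x\in X$ with $y\in\Ee_x^\vee$ contains a subvariety of codimension at most $q$. The set of $x$ with $w\in\Ss_x$ contains one of codimension at most $p$. By Lemma \ref{classes} (2) they have a common point $x$. Since $\Ee_x^\vee$ is the annihilator of $\Ss_x$, we get $y(w)=0$. Hence the linear spans of $U$ and $V$ are orthogonal. Comparing dimensions, we see that $U$ and $V$ are linear subspaces and that $U=V^\perp$.

\quad (b) Let $\kappa(x)$ be the rank of $V\to\Ee_x$. We have $\dim(U\cap\Ee_x^\vee)=r-\kappa(x)$. Every fibre of $\Sigma\to X$ has dimension at least $r-1-p$, so $\kappa\le p$ on $X$. Let $Z$ be an irreducible component of the closed set $\{\kappa<p\}$, let $z\ge0$ be its codimension, and let $p'<p$ be the general value of $\kappa$ on $Z$. Assume $z\le m-p-q$.

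Let $\Sigma_Z$ be the closure of the set of points $(x,[y])$ with $x\in Z$, $\kappa(x)=p'$ and $y\in U\cap\Ee_x^\vee$. It is irreducible and $e(\Sigma_Z)=z+p'$. The cone over its image lies in $U$, so (\ref{dim}) gives
$$g(\Sigma_Z)+p\le e(\Sigma_Z)+q\le m.$$
By (\ref{div}) we have $\sum_k\sigma_k(\Sigma_Z)=RG$ with $R\ne0$ and $\deg R\le z+p'-p<z$. But $\sigma_k(\Sigma_Z)$ is the class of a cycle of codimension $k$ supported on $Z$, so it vanishes for $k<z$. Since $G(0)=1$, this gives $R=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $V$ as in Proposition \ref{linear}. Let $X^\circ$ be the open set where $V\otimes\Oo_X\to\Ee$ has rank $p$, and let $\Aa^\circ\subseteq\Ee_{|X^\circ}$ be the image, which is a subbundle. Define a vector bundle $\Bb^\circ$ of rank $q$ on $X^\circ$ by the exact sequence
\begin{equation}\label{defB}
0\to(\Bb^\circ)^\vee\to(W/V)\otimes\Oo_{X^\circ}\to\Ee_{|X^\circ}/\Aa^\circ\to0.
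\end{equation}
Both $\Aa^\circ$ and $\Bb^\circ$ are globally generated. Let $\Aa$ and $\Bb$ be their reflexive extensions to $X$. Their first Chern classes are effective and add up to $c_1(\Ee)$, so $|c_1(\Aa)|\le c$ and $|c_1(\Bb)|\le c$. Their ranks are less than $4c$, and
$$\codim(X\setminus X^\circ)>m-8c\ge\rho(500c+1).$$
By Proposition \ref{sheaf} with $m'=250c$, the sheaves $\Aa$ and $\Bb$ are quasi-split vector bundles.

Choose a complement $W_1$ of $V$ in $W$. The maps $V\otimes\Oo_{X^\circ}\to\Aa^\circ\to\Ee_{|X^\circ}$ extend to $X$, so $\Aa\oplus(W_1\otimes\Oo_X)\to\Ee$ is surjective everywhere. Its kernel is a vector bundle. By (\ref{defB}) it is isomorphic to $\Bb^\vee$ on $X^\circ$, and hence on $X$. This gives (\ref{main}).

From (\ref{main}) and (\ref{FG}) we get the identity of polynomials $F\,c(\Bb)=G\,c(\Aa^\vee)$. So $F$ divides $c(\Aa^\vee)$ and $G$ divides $c(\Bb)$. Thus $c_p(\Aa)\ne0$ and $c_q(\Bb)\ne0$, and no factor of $\Aa$ or $\Bb$ is trivial.

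It remains to remove the trivial summand which we may have added. Write $\Ee=\Ee_0\oplus\Oo_X^{\oplus v}$. Since $H^0(\Aa^\vee)=0$, the surjection $\Aa\oplus\Oo_X^{\oplus u}\to\Oo_X^{\oplus v}$ vanishes on $\Aa$. So the inverse image of $\Ee_0$ is $\Aa\oplus\Oo_X^{\oplus(u-v)}$, and we get (\ref{main}) for $\Ee_0$.
\end{proof}


\section{Case of Segre varieties and complete intersections}

\begin{proof}[Proof of Theorem \ref{thm2}]
Each $X_i$ satisfies $(\mathrm{B}_m)$ with $m=600\rho c$, so we have (\ref{main}). By the K\"unneth formula $H^1$ vanishes for all line bundles on $X$. Hence $\Aa=\bigoplus\Oo_X(a_i)$ and $\Bb=\bigoplus\Oo_X(b_j)$. The dual of (\ref{main}) is
$$0\to\Ee^\vee\to\Aa^\vee\oplus\Oo_X^{\oplus u}\xrightarrow{\ (\alpha,\beta)\ }\Bb\to0.$$
The map $H^0(\beta):\CC^u\to H^0(\Bb)$ has kernel $H^0(\Ee^\vee)$ and cokernel $H^1(\Ee^\vee)$. The kernel splits off a trivial summand of $\Ee$, and so we may assume $\CC^u\subseteq H^0(\Bb)$.

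Let $\widetilde{\Ee}^\vee$ be the kernel of $(\alpha,\mathrm{ev}):\Aa^\vee\oplus(H^0(\Bb)\otimes\Oo_X)\to\Bb$. Then $\Ee$ is the quotient of $\widetilde{\Ee}$ by a trivial subbundle of rank $h^1(\Ee^\vee)$. Each $X_i$ is projectively normal, so $H^0(\Aa)\otimes H^0(\Bb)\to H^0(\Aa\otimes\Bb)$ is surjective. This means that $\alpha$ factors through $\mathrm{ev}$. Therefore $\widetilde{\Ee}\cong\Aa\oplus\bigoplus P(\Oo_X(b_j))$, and
$$c(\Ee)=c(\widetilde{\Ee})=\frac{\prod_i(1+a_i\cdot t)}{\prod_j(1-b_j\cdot t)}.$$
Since $m\ge2c$, unique factorization shows that this class determines the $a_i$ and the $b_j$.

The condition $c_{r+1}(\widetilde{\Ee})=0$ is clearly necessary for the existence of a bundle of rank $r$. Assume that it holds. If $r\ge\rk\widetilde{\Ee}$, we add a trivial summand. Otherwise the dependency locus of $\rk\widetilde{\Ee}-r$ general sections has the expected codimension and class $c_{r+1}(\widetilde{\Ee})=0$. So it is empty, and the quotient by these sections is a vector bundle of rank $r$.
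\end{proof}

\begin{corollary}
Let $X\subseteq\PP^N$ be a smooth variety of dimension $n$, and let $\Ee$ be a globally generated vector bundle of rank $r<n$ on $X$ with $\det\Ee\cong\Oo_X(c)$, $c>0$.
\begin{itemize}
\item[(i)] If $X$ is a complete intersection and $n>1200c$, then $\Ee$ is a direct sum of line bundles.
\item[(ii)] If $2n-N\ge1200c$, then $\Ee$ is quasi-split.
\end{itemize}
\end{corollary}
\begin{proof}
In both cases we have (\ref{main}), and it is enough to show that $\Bb=0$. Otherwise $\Bb\otimes(\Aa\oplus\Oo_X^{\oplus u})$ is ample, being an iterated extension of ample line bundles. The locus where the first map of (\ref{main}) drops rank has expected codimension $r+1\le n$. It is non-empty by the theorem of Fulton and Lazarsfeld \cite[Theorem 7.2.1]{Laz}, and so $\Ee$ is not locally free, a contradiction.
\end{proof}

\begin{remark}
In \cite{BHM,BHM12,BHMcy} the bundles are studied through their dependency loci. In the range of Theorem \ref{thm2} we can describe all these loci. Let $Y$ be the dependency locus of $r-1$ sections of $\Ee$, and assume that it has codimension $2$. Since $H^1(\Bb^\vee)=0$, the sections lift to $\Aa\oplus\Oo_X^{\oplus u}$ and we get
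$$0\to\Bb^\vee\oplus\Oo_X^{\oplus(r-1)}\to\Aa\oplus\Oo_X^{\oplus u}\to\Ii_Y\otimes\det\Ee\to0.$$
Thus $Y$ is cut out on $X$ by the maximal minors of a matrix of forms.
\end{remark}


\begin{thebibliography}{99}

\bibitem{ACM1} C.~Anghel, I.~Coand\u{a} and N.~Manolache, \emph{Globally generated vector bundles on $\PP^n$ with $c_1=4$}, Mem. Amer. Math. Soc. \textbf{253} (2018); arXiv:1305.3464.

\bibitem{ACM2} C.~Anghel, I.~Coand\u{a} and N.~Manolache, \emph{Globally generated vector bundles with $c_1=5$ on $\PP^n$, $n\ge4$}, arXiv:2002.07167.

\bibitem{AM} C.~Anghel and N.~Manolache, \emph{Globally generated vector bundles on $\PP^n$ with $c_1=3$}, Math. Nachr. \textbf{286} (2013), 1407--1423.

\bibitem{BHM} E.~Ballico, S.~Huh and F.~Malaspina, \emph{Globally generated vector bundles on $\PP^1\times\PP^1\times\PP^1$ with low first Chern classes}, arXiv:1502.06181.

\bibitem{BHM12} E.~Ballico, S.~Huh and F.~Malaspina, \emph{Globally generated vector bundles on the Segre threefold with Picard number two}, arXiv:1501.05600.

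\bibitem{BHMcy} E.~Ballico, S.~Huh and F.~Malaspina, \emph{Globally generated vector bundles on complete intersection Calabi-Yau threefolds}, arXiv:1411.6183.

\bibitem{BHMq} E.~Ballico, S.~Huh and F.~Malaspina, \emph{On higher rank globally generated vector bundles over a smooth quadric threefold}, arXiv:1211.2593.

\bibitem{BV} W.~Barth and A.~Van de Ven, \emph{A decomposability criterion for algebraic $2$-bundles on projective spaces}, Invent. Math. \textbf{25} (1974), 91--106.

\bibitem{Br} R.~Bryant, \emph{Rigidity and quasi-rigidity of extremal cycles in Hermitian symmetric spaces}, arXiv:math/0006186.

\bibitem{dCM} M.~A.~de Cataldo and L.~Migliorini, \emph{The Hard Lefschetz Theorem and the topology of semismall maps}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{35} (2002), 759--772.

\bibitem{DPS} J.-P.~Demailly, T.~Peternell and M.~Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. \textbf{3} (1994), 295--345.

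\bibitem{Ha} R.~Hartshorne, \emph{Stable reflexive sheaves}, Math. Ann. \textbf{254} (1980), 121--176.

\bibitem{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem{Lar} M.~E.~Larsen, \emph{On the topology of complex projective manifolds}, Invent. Math. \textbf{19} (1973), 251--260.

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{MO} A.~W.~Marshall and I.~Olkin, \emph{Inequalities: theory of majorization and its applications}, Academic Press, 1979.

\bibitem{PT} I.~Penkov and A.~S.~Tikhomirov, \emph{On the Barth--Van de Ven--Tyurin--Sato theorem}, arXiv:1405.3897.

\bibitem{Ran} Z.~Ran, \emph{On projective varieties of codimension $2$}, Invent. Math. \textbf{73} (1983), 333--336.

\bibitem{Sa} E.~Sato, \emph{On the decomposability of infinitely extendable vector bundles on projective spaces and Grassmann varieties}, J. Math. Kyoto Univ. \textbf{17} (1977), 127--150.

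\bibitem{SU1} J.~C.~Sierra and L.~Ugaglia, \emph{On globally generated vector bundles on projective spaces}, J. Pure Appl. Algebra \textbf{213} (2009), 2141--2146.

\bibitem{SU2} J.~C.~Sierra and L.~Ugaglia, \emph{On globally generated vector bundles on projective spaces II}, J. Pure Appl. Algebra \textbf{218} (2014), 174--180.

\bibitem{Si} C.~Simpson, \emph{Higgs bundles and local systems}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{75} (1992), 5--95.

\bibitem{Ty} A.~N.~Tyurin, \emph{Finite dimensional vector bundles over infinite varieties}, Math. USSR Izv. \textbf{10} (1976), 1187--1204.

\bibitem{Wo} A.~Wolfe, \emph{Asymptotic invariants of graded systems of ideals and linear systems on projective bundles}, Ph.D. thesis, University of Michigan, 2005.

\end{thebibliography}

\end{document}
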